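# On Lipschitz sections and the global geometry of Teichmüller spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the projection from Beltrami coefficients onto a Teichmüller space has a Lipschitz section if and only if the space is finite dimensional. In the infinite dimensional case there is not even a uniformly continuous section, and the space is not an absolute Lipschitz retract. We also show that no infinite dimensional Teichmüller space is quasi-isometric to a Banach space, although each of them is locally bi-Lipschitz equivalent to $\ell^\infty$.

## 1 Introduction

A natural way to study a metric space is to compare it with a model. A Teichmüller space $T(R)$ comes with two models: its tangent space, and the ball $M(R)$ of Beltrami coefficients, of which it is a metric quotient. Recall that a section of the projection $\Phi:M(R)\to T(R)$ is a choice of one quasiconformal map in each Teichmüller class. Continuous sections always exist (see [DE]), while holomorphic ones do not exist in dimension greater than one (see [Ea]). Two related theorems say that quasiconformal representatives cannot be chosen so as to respect composition, either for quasisymmetric maps of the circle [EM] or for the mapping classes of a closed surface of large genus [Ma]. The purpose of this paper is to decide how well the two models describe the Teichmüller distance globally.

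In infinite dimension the known results suggest that they describe it very well. Fletcher [Fl] proved that $T(R)$ is locally bi-Lipschitz equivalent to $\ell^\infty$ (see also [FM]), and Earle–Li [EL] found isometrically embedded infinite dimensional polydisks in it. Hu–Shen [HS] showed that the distance is given to first order by the tangent norm, and constructed equilateral geodesic triangles with arbitrary angles. Their triangles lie in a bidisk, so this too is a phenomenon of the supremum metric. In finite dimension, Haettel–Hoda–Petyt [HHP] proved that $T(R)$ is quasi-isometric to an injective metric space, a class of which $\ell^\infty$ is the basic example. One might expect the same to hold all the more in infinite dimension.

In this paper we show that it fails there. We first attach a conformal structure to a sum of Liouville currents and estimate its position in $T(R)$. This lets us lift many points to $M(R)$ at once with control of all their mutual distances. It follows that **every finite dimensional Teichmüller space has a Lipschitz section** (Theorem 5.1). We then construct, in every infinite dimensional Teichmüller space, finite configurations which obstruct such a lifting. Thus **the existence of a Lipschitz section, of a uniformly continuous section, and of Lipschitz extensions for maps into $T(R)$ are each equivalent to finite dimensionality** (Theorem 7.1). In particular, no method of extending quasisymmetric maps to the disk is uniformly continuous for the Teichmüller distance. Finally, combining the lifting with the obstruction, we prove that **no infinite dimensional Teichmüller space is quasi-isometric to any normed space** (Theorem 7.2). So Fletcher's theorem has no global version, whatever Banach space is taken as the model.

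## 2 Preliminaries

In this section we fix notation and list the classical facts that we use. They can be found in [GL], [Le], [LV].

Let $R=\Delta/\Gamma$ be a hyperbolic Riemann surface, where $\Delta$ is the unit disk. Let $\rho$ be the hyperbolic distance in $\Delta$, of curvature $-4$. We regard $M(R)$ as the set of $\Gamma$-invariant Beltrami coefficients on $\Delta$. For $\mu\in M(R)$, let $f^\mu$ be the quasiconformal self-map of $\Delta$ with coefficient $\mu$ which fixes three chosen boundary points. When $\Delta$ is replaced by the upper half-plane, these points are $0,1,\infty$.

Two coefficients have the same class $x=\Phi(\mu)=[\mu]$ in $T(R)$ when the maps $f^\mu$ have the same boundary values $h_x$. With $K$ denoting the maximal dilatation, set
$$d(\mu,\nu)=\tfrac12\log K\big(f^\mu\circ(f^\nu)^{-1}\big)=\operatorname*{ess\,sup}_z\rho(\mu(z),\nu(z)).$$
The Teichmüller distance $\tau(x,y)$ is the infimum of $d(\mu,\nu)$ over $\mu\in x$ and $\nu\in y$. For each fixed $\mu\in x$ it is attained by some $\nu\in y$.

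The space $T(R)$ is geodesic, and it is proper when its dimension is finite. The inclusion $T(R)\to T(\Delta)$ is $1$-Lipschitz. A quasiconformal map between two surfaces induces isometries of their spaces $M$ and $T$ which commute with $\Phi$. We use such allowable maps to move any given coefficient to $0$.

The maps $f^\mu$ with $\|\mu\|_\infty\le k<1$ form a compact set for uniform convergence on $\overline\Delta$. Both $d$ and $\tau$ are lower semicontinuous for this convergence. If $\mu_j\to\mu$ in measure and $\|\mu_j\|_\infty\le k$, then $f^{\mu_j}\to f^\mu$ uniformly.

The *modulus* of a pair $(I,J)$ of disjoint closed arcs of $\partial\Delta$ is the modulus of the family of curves joining them in $\Delta$. The two complementary arcs have the reciprocal modulus. We call $(I,J)$ an *$x$-square* if $(h_x(I),h_x(J))$ has modulus $1$. We need two facts.

**(A)** [BA] If a $K$-quasiconformal self-map of the upper half-plane fixes $\infty$, then the images of two adjacent intervals of equal length have lengths in ratio at most $e^{\pi K}$.

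**(B)** [BA], [DE] If $(h_y(I),h_y(J))$ has modulus at most $m$ for every $x$-square $(I,J)$, then $\tau(x,y)\le C(m)$. Indeed, $h_y\circ h_x^{-1}$ is then quasisymmetric with a constant depending only on $m$. Its Douady–Earle extension is compatible with the groups and has dilatation bounded in terms of $m$.

Throughout, $C$ denotes a universal constant and $C(\cdot)$ a constant depending only on the indicated quantities. Their values may change from line to line.

## 3 A comparison theorem

Let $\mathcal G$ be the space of oriented geodesics $\ell=(a,b)$ of $\Delta$, with the Liouville measure $\mathcal L=|da||db|/|a-b|^2$. The measure of a box $I\times J$ is the logarithm of a cross-ratio of its four endpoints. In the half-plane,
$$\mathcal L([-s,0]\times[t,\infty])=\log(1+s/t).$$
The Liouville current of $x\in T(R)$ is the $\Gamma$-invariant measure $\mathcal L_x(E)=\mathcal L(h_x(E))$ (see [Bo], [BS]). By (A),
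$$\mathcal L_y(I\times J)\le 4e^{2\tau(x,y)}\quad\text{for every $x$-square }(I,J).\tag{3.1}$$

Let $\Lambda$ be a finite positive linear combination of Liouville currents. We attach a conformal structure to $\Lambda$ in two stages. The first is a smoothed form of Busemann's construction of metrics from measures on lines [Bu]; for currents, compare [DM]. The second is the Binet–Legendre construction (see [MT]). A different passage from currents to Teichmüller space, on closed surfaces, is studied in [HeS].

Fix a smooth function $\chi$ which equals $0$ on $(-\infty,-1]$, equals $1$ on $[1,\infty)$, and has $\chi'>0$ in between. For $\varepsilon>0$ let $u_\ell(z)=\chi(\rho_\ell(z)/\varepsilon)$, where $\rho_\ell$ is the signed distance to $\ell$. For a tangent vector $v$ at $z$, set
$$N(v)=\int_{\mathcal G}|du_\ell(v)|\,d\Lambda(\ell).\tag{3.2}$$

This is a continuous $\Gamma$-invariant field of norms. It is comparable to the hyperbolic norm, with constants depending on $\Lambda$ and $\varepsilon$. For the upper bound, the geodesics within $\varepsilon$ of $z$ are covered by boundedly many $[0]$-squares, and (3.1) applies. For the lower bound, the geodesics within $\varepsilon/2$ of $z$ which are uniformly transverse to $v$ contain a Möbius image of a fixed box. By quasisymmetry, all such boxes have $\Lambda$-measure bounded below.

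Let $B$ be the unit ball of $N$ at $z$. Let $g$ be the Riemannian metric dual to the quadratic form
$$\alpha\mapsto |B|^{-1}\int_B\alpha(v)^2\,dv$$
on covectors. By John's ellipse theorem, $|v|_g$ and $N(v)$ agree up to a universal factor. The Beltrami coefficient of $g$ therefore belongs to $M(R)$. We denote it by $\mu(\Lambda,\varepsilon)$.

**Theorem 3.1.** *Let $\Lambda,\Lambda'$ be finite positive combinations of Liouville currents of points of $T(R)$.*

*(i) If $\Lambda\le a\Lambda'$ and $\Lambda'\le a\Lambda$, then for every $\varepsilon>0$,*
$$d\big(\mu(\Lambda,\varepsilon),\mu(\Lambda',\varepsilon)\big)\le\min\{2\log a,\ \log a+C\}.$$

*(ii) Suppose that $\Lambda\ge\mathcal L_x$, and that $\Lambda(I\times J)\le A$ for every $x$-square $(I,J)$. Then for all sufficiently small $\varepsilon$,*
$$\tau\big(x,[\mu(\Lambda,\varepsilon)]\big)\le C(A).$$

The point is that $C(A)$ does not depend on how far $x$ is from the base point. The following consequence will be used in §6.

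**Corollary 3.1.** *Let $h$ be an increasing $e^t$-bi-Lipschitz homeomorphism of the real line, $t\ge1$. Then its class in the universal Teichmüller space is at distance at most $\log t+C$ from the base point.*

*Proof.* Let $x$ be the base point and $y$ the class of $h$. Cross-ratios change under $h^{\pm1}$ by a factor at most $e^{4t}$. So $\mathcal L_y\le5t$ on $x$-squares and $\mathcal L_x\le 5t$ on $y$-squares. Set
$$\Lambda=\mathcal L_x+t^{-1}\mathcal L_y,\qquad \Lambda'=t^{-1}\mathcal L_x+\mathcal L_y.$$
Part (ii), with $A=6$, applies to $(\Lambda,x)$ and to $(\Lambda',y)$. Part (i) applies with $a=t$. The triangle inequality gives the result. ∎

For the proof of Theorem 3.1 we need a case of the coarse Helly theorem (compare [CDV]).

**Lemma 3.1.** *There is a universal $c$ with the following property. Suppose a family of closed hyperbolic half-planes has pairwise distances at most $1$ and contains the four half-planes bounded by two crossing geodesics. Then some point is within $c$ of every member of the family.*

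*Proof.* Given three members, choose for each pair a point within $1$ of both. Each side of the resulting triangle lies in the $1$-neighborhood of one member, since that neighborhood is convex. Triangles are uniformly thin, so the closed $c$-neighborhoods of any three members meet, for a universal $c$. By Helly's theorem in the Klein model, any finitely many of these neighborhoods meet. Those of the four special members have compact intersection, and the lemma follows. ∎

*Proof of Theorem 3.1.* In (i) the unit balls satisfy $B\subset aB'$ and $B'\subset aB$. Each of the forms $\int_B\alpha^2$ and $\int_{B'}\alpha^2$ is then at most $a^4$ times the other. So the dilatation of $g'$ with respect to $g$ is at most $a^4$. It is also at most $Ca^2$, because $g$ and $g'$ are universally comparable to $N$ and $N'$. This proves (i). We prove (ii) in three steps, writing $h=h_x$.

**Step 1** Constructing a map $\psi:\Delta\to\Delta$

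For a closed half-plane $H$, let $h(H)$ be the half-plane whose ideal arc is the image under $h$ of that of $H$. Two disjoint half-planes are close exactly when their ideal arcs have large modulus. Since $h$ has a quasiconformal extension, for all small $\varepsilon$ any two half-planes at distance at most $4\varepsilon$ have images at distance at most $1$. Fix such an $\varepsilon$.

Divide $\Delta$ into countably many Borel sets of diameter at most $\varepsilon$. For each piece, choose a point in it and apply Lemma 3.1 to the images of all half-planes within $2\varepsilon$ of that point. Let $\psi$ be equal, on the piece, to the point given by the lemma. Then $\psi$ is a Borel map, and
$$\rho(z,H)\le\varepsilon\quad\Longrightarrow\quad\rho(\psi(z),h(H))\le c.\tag{3.3}$$
Applying (3.3) to small half-planes around a point $\zeta\in\partial\Delta$ shows that
$$\psi(z)\to h(\zeta)\quad\text{as }z\to\zeta.\tag{3.4}$$

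**Step 2** Estimating lengths and areas

Suppose that the geodesic $h(\ell)$ separates the closed disks of radius $c$ about $\psi(z)$ and $\psi(z')$. By (3.3), $z$ and $z'$ lie on opposite sides of $\ell$, at distance more than $\varepsilon$ from it. Hence $|u_\ell(z)-u_\ell(z')|=1$.

There is a universal $c'$ such that the geodesics separating two disks of radius $c$ have Liouville measure at least $1$ whenever the centers are more than $c'$ apart. Since $\Lambda\ge\mathcal L_x$, (3.2) and Fubini's theorem give
$$z,z'\text{ are joined by a curve of $N$-length}<1\quad\Longrightarrow\quad\rho(\psi(z),\psi(z'))\le c'.\tag{3.5}$$

Next let $E_w=\{z:\rho(\psi(z),w)\le1\}$. If $du_\ell\ne0$ at a point $z\in E_w$, then (3.3) applies to both half-planes bounded by $\ell$. So $h(\ell)$ passes within $c+1$ of $w$. Let $\mathcal G_w$ be the set of all $\ell$ with this last property. It is covered by a universal number of $x$-squares, so $\Lambda(\mathcal G_w)\le CA$.

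By (3.2), the dual unit ball of $N$ is the integral of the segments $[-du_\ell,du_\ell]$. Its area is therefore $2\iint|du_\ell\wedge du_{\ell'}|\,d\Lambda\,d\Lambda$, and this density is universally comparable to the area element of $g$.

For values in $(0,1)$, the level sets of $u_\ell$ are circular arcs through the endpoints of $\ell$. Two such arcs belonging to different geodesics meet in at most two points. The area formula gives $\int_\Delta|du_\ell\wedge du_{\ell'}|\le2$, and the integrand vanishes if the two geodesics coincide. Consequently,
$$\operatorname{Area}_g(E_w)\le C\Lambda(\mathcal G_w)^2\le CA^2.\tag{3.6}$$

**Step 3** Estimating the modulus of a square

Let $(I,J)$ be an $x$-square. After composing $h$ and $\psi$ with a Möbius map, we may assume that $h(I)$ and $h(J)$ are opposite quarters of the circle. Set $\theta(z)=1-|\psi(z)|$.

Let $\{w_j\}$ be a maximal $1$-separated set in $(\Delta,\rho)$. Comparison with Euclidean area gives $\sum(1-|w_j|)^2\le C$. Thus by (3.6),
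$$\int_\Delta\theta^2\,dA_g\le CA^2.$$

A locally rectifiable curve $\gamma$ from $I$ to $J$ has infinite $N$-length at both ends. Cut it into arcs $\gamma_m$ of $N$-length $1/2$, with endpoints $z_m,z_{m+1}$, $m\in\mathbb Z$. By (3.5), $\theta$ is comparable to $\theta(z_m)$ on $\gamma_m$, and $|\psi(z_{m+1})-\psi(z_m)|\le C\theta(z_m)$. Summing and using (3.4), we get
$$C\int_\gamma\theta\,ds_g\ge\sum_m|\psi(z_{m+1})-\psi(z_m)|\ge\sqrt2.$$
Hence $(I,J)$ has modulus at most $CA^2$ in the conformal structure of $g$. Now (ii) follows from (B). ∎

## 4 Simultaneous lifting

Any two points of $T(R)$ can be lifted to $M(R)$ without changing their distance. We now lift many points at once. The weights in the proof are like those in Patterson's construction of measures on limit sets [Pa].

**Theorem 4.1.** *Let $R$ be any hyperbolic Riemann surface and $p\ge2$. Let $Y\subset T(R)$ be a nonempty countable set such that*
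$$\sum_{y'\in Y}e^{(2-p)\tau(y,y')}\le A\quad\text{for all }y\in Y.\tag{4.1}$$
*Then there is a map $s:T(R)\to M(R)$ such that $\tau(\Phi(s(y)),y)\le C(A)$ for $y\in Y$, and*
$$d(s(x),s(x'))\le\min\{2p\,\tau(x,x'),\ p\,\tau(x,x')+C\},\qquad x,x'\in T(R).\tag{4.2}$$

Take $p=2$ and $Y$ finite, and move each $s(y)$ to a nearest point of the class $y$. This gives the following corollary.

**Corollary 4.1.** *Any $k$ points $y_1,\dots,y_k$ of any Teichmüller space have representatives $\mu_1,\dots,\mu_k$ such that*
$$d(\mu_i,\mu_j)\le2\tau(y_i,y_j)+C(k).$$

*Proof of Theorem 4.1.* First let $Y$ be finite, and set
$$\Lambda_x=\sum_{y\in Y}e^{-p\tau(x,y)}\mathcal L_y,\qquad s(x)=\mu(\Lambda_x,\varepsilon).$$
Since $\Lambda_x\le e^{p\tau(x,x')}\Lambda_{x'}$, Theorem 3.1(i) gives (4.2). For $y\in Y$ we have $\Lambda_y\ge\mathcal L_y$. By (3.1) and (4.1), $\Lambda_y\le4A$ on $y$-squares. So Theorem 3.1(ii) gives the other assertion, if $\varepsilon$ is small enough for all $y\in Y$.

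In general, exhaust $Y$ by increasing finite sets $Y_j$ containing a point $y_0$. Let $s_j$ be the corresponding maps, and fix $\mu_0\in y_0$. Choose $\nu_j\in y_0$ with $d(\nu_j,s_j(y_0))\le C(A)$.

The map $(f^{\nu_j})^{-1}\circ f^{\mu_0}$ commutes with $\Gamma$ and is the identity on $\partial\Delta$. Precomposition with it is an isometry of $M(R)$ which preserves every class and takes $\nu_j$ to $\mu_0$. We may therefore assume that $d(s_j(y_0),\mu_0)\le C(A)$.

For each $x$ the maps $f^{s_j(x)}$ are now uniformly quasiconformal. Define $f^{s(x)}$ as their uniform limit along one fixed free ultrafilter. Both estimates pass to the limit by lower semicontinuity. ∎

## 5 Existence of Lipschitz sections

**Theorem 5.1.** *Suppose that $T(R)$ has finite complex dimension $\xi$. Then there is a map $\sigma:T(R)\to M(R)$ such that $\Phi\circ\sigma=\mathrm{id}$ and*
$$d(\sigma(x),\sigma(x'))\le C(\xi)\,\tau(x,x').$$

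For a mapping class $\gamma$ of $R$, let $K_0(\gamma)$ be the least dilatation of a representative. Evaluating $\sigma$ on the orbit of the base point gives the following corollary. It should be compared with the non-realizability theorem of [Ma].

**Corollary 5.1.** *On a surface of finite analytic type one can choose a quasiconformal representative $F_\gamma$ of each mapping class $\gamma$ so that, for all $\gamma_1,\gamma_2$,*
$$K(F_{\gamma_1}\circ F_{\gamma_2}^{-1})\le K_0(\gamma_1\gamma_2^{-1})^{C(\xi)}.$$

Theorem 4.1 will give a section up to a bounded error. We remove the error by a Lipschitz form of homotopy lifting; compare the fibre bundle theorem of Earle–Eells [EE]. Two lemmas are needed, both valid in every dimension. Below, $B(\cdot,r)$ denotes a closed ball.

**Lemma 5.1.** *There are universal constants $0<r_0<1/2$ and $C_0\ge1$ such that, for each $m\in M(R)$:*

*(i) $B([m],r_0)$ is $C_0$-bi-Lipschitz equivalent to a subset of a complex Banach space of the same dimension as $T(R)$;*

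*(ii) there is a $C_0$-Lipschitz map $P_m:B(m,r_0)\times B([m],r_0)\to M(R)$ with $\Phi(P_m(\mu,x))=x$ and $P_m(\mu,[\mu])=\mu$.*

*Proof.* We may assume $m=0$. Let $\beta$ be the Bers map from $M(R)$ to the space of bounded holomorphic quadratic differentials. It is holomorphic, has norm at most $6$, and induces an injection on $T(R)$. The Ahlfors–Weill section is a linear map $S$ of norm $1/2$ with $\beta(S\phi)=\phi$ for $\|\phi\|<2$.

On $\|\mu\|_\infty\le1/2$, the first two derivatives of $\beta$ are universally bounded by Cauchy's estimates, and $d$ is comparable to the norm distance. Thus $\beta$ on $T(R)$ and its local inverse $\Phi\circ S$ are Lipschitz near the base point. This is (i).

For (ii), consider the map
$$\phi\mapsto\phi-\beta(\mu+S\phi)+\beta(x).$$
Its derivative vanishes at $\mu=0$, $\phi=0$. So if $r_0$ is small, it is a $1/2$-contraction of a ball of universal radius about $0$ into itself. Its fixed point $\phi(\mu,x)$ is Lipschitz in $(\mu,x)$ and vanishes when $x=[\mu]$. Set $P_0(\mu,x)=\mu+S\phi(\mu,x)$. ∎

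**Lemma 5.2.** *For each $y\in T(R)$ there is a map $c_y:T(R)\times T(R)\times[0,1]\to T(R)$ such that*
$$c_y(x',x,0)=x',\qquad c_y(x',x,1)=c_y(x,x,t)=x.$$
*For $x,x'\in B(y,r)$, it is $C(r)$-Lipschitz and takes values in $B(y,C(r))$.*

*Proof.* We may assume that $y$ is the base point. Let $e(x)$ be the Beltrami coefficient of the Douady–Earle extension of $h_x$, and set
$$c_y(x',x,t)=[(1-t)e(x')+te(x)].$$
By [DE], $\|e(x)\|_\infty\le k(r)<1$ on $B(y,r)$. It remains to show that $e$ is $C(r)$-Lipschitz there.

The extension $w=w(z)$ of a homeomorphism $h$ is defined by
$$\int_{\partial\Delta}\frac{h(\zeta)-w}{1-\bar wh(\zeta)}\,\frac{|d\zeta|}{|\zeta-z|^2}=0.$$
This equation is nondegenerate in $w$, and $w(z)$ is a diffeomorphism [DE]. The left side is smooth in $z$, in $w$, and in $h$ for the supremum norm. By the implicit function theorem, the complex dilatation at $0$ is a locally Lipschitz function of $h$. It is therefore Lipschitz on the compact set of normalized maps with an $e^{2r}$-quasiconformal extension.

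Moreover, $\sup|h_x-h_{x'}|\le C\tau(x,x')$. Indeed, by Teichmüller's distortion theorem, a $K$-quasiconformal map of the sphere fixing three points moves every other point by at most $\frac12\log K$ in the hyperbolic metric of their complement. That metric dominates a multiple of the spherical one. Hence
$$|e(x)(0)-e(x')(0)|\le C(r)\tau(x,x').$$
This holds in $T(\Delta)$, so conformal naturality gives the same bound at every point of $\Delta$. ∎

*Proof of Theorem 5.1.* We may assume $\xi\ge1$.

**Step 1** Constructing an approximate section

By Lemma 5.1(i), a ball of radius $r\le r_0$ is covered by $N_0=C^\xi$ balls of radius $r/2$. Since $T(R)$ is geodesic, increasing the radius of a ball by $r_0/2$ multiplies the number of $r_0/2$-balls needed to cover it by at most $N_0$. So a maximal $1$-separated set $Y$ has at most $e^{C\xi(r+1)}$ points in any ball of radius $r$.

Thus (4.1) holds with $p=C\xi$ and $A=C(\xi)$. Every point is within $1$ of $Y$, so Theorem 4.1 gives a $C(\xi)$-Lipschitz map $s$ with
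$$\tau(\Phi(s(x)),x)\le C(\xi),\qquad x\in T(R).\tag{5.1}$$

In the next two steps we use the following cutoff functions. For $\delta\le r_0/3$, let $y_1,y_2,\dots$ be a maximal $\delta$-separated set. Let $\varphi_j:T(R)\to[0,1]$ be a $\delta^{-1}$-Lipschitz function which equals $1$ on $B(y_j,\delta)$ and $0$ outside $B(y_j,2\delta)$. Each ball of radius $\delta$ meets at most $N_0^3$ of the balls $B(y_j,2\delta)$. At each point, some $\varphi_j$ equals $1$.

**Step 2** Constructing a homotopy

Take $\delta=r_0/3$, and define
$$q_0(x,t)=\Phi(s(x)),\qquad q_j(x,t)=c_{y_j}\big(q_{j-1}(x,t),\,x,\,t\varphi_j(x)\big).$$
On any ball of radius $\delta$, at most $N_0^3$ of these steps change the map. By (5.1) and Lemma 5.2, the limit $q$ is $C(\xi)$-Lipschitz over each such ball. Since $T(R)$ is geodesic, $q$ is Lipschitz on $T(R)\times[0,1]$ with a constant $L_1=C(\xi)\ge 1$.

Clearly $q(x,0)=\Phi(s(x))$. Also $q(x,1)=x$: this value is reached when $\varphi_j(x)=1$, and it does not change afterwards.

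**Step 3** Lifting the homotopy

Let $\eta$ be the reciprocal of the least integer exceeding $2C_0L_1/r_0$. Suppose that $t_0\le1-\eta$ and that $s_0$ is a Lipschitz map with $\Phi\circ s_0=q(\cdot,t_0)$. We construct a Lipschitz lift of $q(\cdot,t_0+\eta)$.

Choose $\delta\le r_0/3$ so small that $d(s_0(x),s_0(y))\le r_0/2$ whenever $\tau(x,y)\le3\delta$. With the cutoffs for this $\delta$, set
$$t_j(x)=t_0+\eta\max_{i\le j}\varphi_i(x).$$
Define
$$s_j(x)=P_{s_0(y_j)}\big(s_{j-1}(x),\,q(x,t_j(x))\big)\quad\text{for }x\in B(y_j,3\delta),$$
and $s_j(x)=s_{j-1}(x)$ elsewhere. By induction and Lemma 5.1(ii),
$$\Phi(s_j(x))=q(x,t_j(x)),\qquad d(s_j(x),s_{j-1}(x))\le C_0L_1\big(t_j(x)-t_{j-1}(x)\big).$$
Thus $d(s_j(x),s_0(x))\le C_0L_1\eta\le r_0/2$. Together with $L_1\eta\le r_0/2$, this shows that both arguments of $P$ always lie in its domain.

A ball of radius $\delta/2$ is affected only by those $j$ for which it meets $B(y_j,2\delta)$. There are at most $N_0^3$ such $j$, and for each of them the ball lies inside $B(y_j,3\delta)$. So $\lim_js_j$ is a Lipschitz lift of $q(\cdot,t_0+\eta)$. Its Lipschitz constant depends only on $\xi$ and on that of $s_0$.

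Starting from $s$ and repeating this $1/\eta$ times, we obtain the section $\sigma$. ∎

## 6 An example

In this section we construct the obstruction. For $v,w\in\{0,1\}^n$, let $|v-w|$ be the number of places in which they differ. We call $v$ and $w$ adjacent if $|v-w|=1$.

**Theorem 6.1.** *For every sufficiently large $n$ there is an integer $\xi_n$ with the following property. If $\xi_n\le\dim T(R)\le\infty$, then there are points $y_w\in T(R)$, $w\in\{0,1\}^n$, such that:*

*(i) $\tau(y_v,y_w)\le\log(|v-w|\log n)+C$ for $v\ne w$;*

*(ii) whenever points $x_w\in T(R)$ satisfy $\tau(x_w,y_w)\le\frac14\log n$ for all $w$, there are adjacent $v,w$ with $\tau(x_v,x_w)\ge\log\log n-C$.*

By (i), the edges of this cube have length at most $\log\log n+C$. By (ii), the cube has no version with substantially shorter edges, even if its vertices may move much farther than the length of an edge.

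We shall construct the cube in $T(\Delta)$ and carry it to $T(R)$ by means of the following lemma.

**Lemma 6.1.** *Let $r<1$. If $\dim T(R)$ is infinite or sufficiently large in terms of $r$, then $R$ is quasiconformally equivalent to a surface with a universal covering that is injective on $\{|z|\le r\}$.*

*Proof.* If $\Gamma$ is of the second kind, then $R$ already contains an embedded hyperbolic half-plane. Otherwise $R$ has finite analytic type or infinitely generated fundamental group. In both cases, cutting the handles of a large compact subsurface gives a $\pi_1$-injective compact subsurface $\Sigma$ of genus zero with $b$ boundary curves. Here $b$ can be made as large as we wish by taking the dimension large.

Let $\Omega_\varepsilon$ be the sphere minus the closed $\varepsilon$-disks about the $b$-th roots of unity. Change the conformal structure of $R$ on a compact set so that the interior of $\Sigma$ becomes $\Omega_\varepsilon$. The covering surface corresponding to $\pi_1(\Sigma)$ is planar and contains $\Omega_\varepsilon$. Embed it conformally in the sphere by a map $\iota$ which fixes the points $0,\frac12,\infty$ of $\Omega_\varepsilon$, and call the image $G$.

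As $\varepsilon\to0$, the maps $\iota$ form a normal family off the roots of unity. Every limit is univalent, hence Möbius, hence the identity. The circle of radius $1/b$ about a root is essential in $\Sigma$, so its image under $\iota$ surrounds a point outside $G$. We may therefore fix $\varepsilon$ so that:

- $\iota(\Omega_\varepsilon)$ contains $\{|z|\le1-1/b\}$;
- $G$ omits a point within $2/b$ of each root.

Let $\pi_b:\Delta\to G$ be the universal covering with $\pi_b(0)=0$ and $\pi_b'(0)>0$. Schwarz's lemma gives $\pi_b'(0)\ge1-1/b$. As $b\to\infty$, the maps $\pi_b$ form a normal family by Montel's theorem. Every limit omits the unit circle by Hurwitz's theorem, and so is the identity by Schwarz's lemma.

For large $b$, therefore, $\pi_b$ maps $\{|z|\le r\}$ injectively into $\iota(\Omega_\varepsilon)$. This last set projects injectively to the surface. ∎

*Proof of Theorem 6.1.*

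**Step 1** Constructing the cube in $T(\Delta)$

We use the upper half-plane. For $w\in\{0,1\}^n$ and $0\le k\le n$, let $I_{w,k}\subset[0,1]$ be the dyadic interval of length $2^{-k}$ with binary digits $w_1,\dots,w_k$. Write $I_w=I_{w,n}$.

Let $h_w$ be the homeomorphism of the line which is the identity outside $[0,1]$, is affine on each $I_v$, and satisfies
$$|h_w(I_v)|=n^{-|v-w|}(1-1/n)^{n-|v-w|}.\tag{6.1}$$
These lengths add up to $1$. For $n\ge3$ we have $|h_w(I_w)|>1/4$.

Changing one digit of $w$ changes each length in (6.1) by a factor $(n-1)^{\pm1}$. So $h_v\circ h_w^{-1}$ is $n^{|v-w|}$-bi-Lipschitz. By Corollary 3.1, the classes of the maps $h_w$ satisfy (i) in $T(\Delta)$.

**Step 2** Carrying the cube to $T(R)$

By Lemma 6.1 and an allowable map, we may assume that $\Delta\to R$ is injective on $\{|z|\le r\}$, with $r$ as close to $1$ as we wish. For $\mu\in M(\Delta)$, define $\mu^r\in M(R)$ as follows. It equals $\mu(z/r)$ on $\{|z|<r\}$, is extended by invariance to the $\Gamma$-translates of this disk, and is $0$ elsewhere.

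Suppose $\mu$ and $\nu$ are equivalent. Then $(f^\mu)^{-1}\circ f^\nu$ is the identity on $\partial\Delta$. Rescale it to $\{|z|\le r\}$, extend it equivariantly to the translates, and let it be the identity elsewhere. The resulting map shows that $\mu^r$ and $\nu^r$ are equivalent. Hence $[\mu]\mapsto[\mu^r]$ is a well-defined $1$-Lipschitz map $T(\Delta)\to T(R)$.

Let $y_w$ be the image of the class of $h_w$. Then (i) holds. As $r\to1$, $\mu^r\to\mu$ in measure, whatever the group $\Gamma$ may be. So for $r$ close enough to $1$, depending only on $n$,
$$|h_{y_w}(I_w)|\ge1/4\quad\text{for all }w.\tag{6.2}$$

**Step 3** Finding a long edge

Let $x_w$ be as in (ii), and write $g_w=h_{x_w}$. The map $g_w\circ h_{y_w}^{-1}$ fixes $0,1,\infty$ and has a $\sqrt n$-quasiconformal extension. By (A), halving an interval divides the length of its image under this map by at most $1+e^{\pi\sqrt n}\le e^{4\sqrt n}$.

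By (6.2), $h_{y_w}(I_w)$ contains a dyadic interval of length $1/8$. Thus $|g_w(I_w)|\ge e^{-12\sqrt n}$. In other words, the nonnegative numbers
$$a(w,k)=\log\frac{|g_w(I_{w,k-1})|}{|g_w(I_{w,k})|}$$
satisfy $\sum_{k=1}^na(w,k)\le12\sqrt n$ for each $w$.

Sum this over all $w$, and group the terms according to the $n2^{n-1}$ edges of the cube. We find $v,w$ which differ only in the $k$-th place, say $v_k=0$ and $w_k=1$, such that
$$a(v,k)+a(w,k)\le24/\sqrt n.$$
The intervals $I'=I_{v,k}$ and $I''=I_{w,k}$ are the left and right halves of the same interval $[\alpha,\beta]$. For large $n$, with $\eta=48/\sqrt n$, we get
$$|g_v(I'')|\le\eta|g_v(I')|,\qquad |g_w(I')|\le\eta|g_w(I'')|.$$

Consider the semicircles centered at the image of the midpoint of $[\alpha,\beta]$. They show that the image of the pair $(I',[\beta,\infty])$ under $g_v$ has modulus at least $m=\pi^{-1}\log(1/\eta)$. Likewise, the image of the complementary pair $(I'',[-\infty,\alpha])$ under $g_w$ has modulus at least $m$. So the image of the first pair under $g_w$ has modulus at most $1/m$.

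Every quasiconformal extension of $g_w\circ g_v^{-1}$ therefore has dilatation at least $m^2$. This gives
$$\tau(x_v,x_w)\ge\log m\ge\log\log n-C.$$
∎

## 7 Finite and infinite dimension

A metric space $X$ is an *absolute Lipschitz retract* if there is a constant $L$ such that every Lipschitz map into $X$ from a subset of a metric space extends to the whole space, with the Lipschitz constant multiplied by at most $L$. Injective spaces are those for which $L=1$.

**Theorem 7.1.** *For a hyperbolic Riemann surface $R$, the following are equivalent:*

1. *$T(R)$ is finite dimensional.*
2. *$\Phi:M(R)\to T(R)$ has a Lipschitz section.*
3. *$\Phi$ has a uniformly continuous section.*
4. *There are a section $\sigma$, not necessarily continuous, and a number $\delta>0$ such that $d(\sigma(x),\sigma(x'))$ is bounded on the pairs with $\tau(x,x')\le\delta$.*
5. *$T(R)$ is an absolute Lipschitz retract.*
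6. *$T(R)$ is quasi-isometric to an absolute Lipschitz retract.*

*Moreover, the best constants in (2) and (5) tend to infinity with the dimension.*

The implication from (1) to (6) is already contained in [HHP]. Applying the theorem to $R=\Delta$ gives the following corollary. It covers the Beurling–Ahlfors, Douady–Earle and harmonic extensions, and every other one.

**Corollary 7.1.** *Let $E$ be any rule which assigns a quasiconformal extension to each quasisymmetric homeomorphism of the circle, and let $K>1$. Then the dilatation of $E(g)\circ E(h)^{-1}$ is unbounded on the pairs $g,h$ for which $g\circ h^{-1}$ has a $K$-quasiconformal extension.*

Thus the identity $E(g\circ h)=E(g)\circ E(h)$, which cannot hold exactly by [EM], cannot hold in this approximate sense either.

**Theorem 7.2.** *An infinite dimensional Teichmüller space is not quasi-isometric to any normed space. In particular, it is neither bi-Lipschitz equivalent nor uniformly homeomorphic to any Banach space.*

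The second sentence follows from the first, because a uniform homeomorphism between geodesic spaces is a quasi-isometry.

Both theorems are proved with one invariant. We say that a metric space $(X,d_X)$ has *property (S) with constant $L$* if the following holds. Let $(V,d_V)$ be a finite metric space, let $D\ge1$, and let $y_v\in X$, $v\in V$, satisfy
$$d_X(y_v,y_w)\le d_V(v,w)+D.$$
Then there are points $x_v\in X$ with
$$d_X(x_v,y_v)\le LD,\qquad d_X(x_v,x_w)\le L(d_V(v,w)+1).$$

**Lemma 7.1.**

*(i) Lipschitz maps into $M(R)$ extend from subsets of finite metric spaces, with a universal loss in the constant.*

*(ii) Any space with such an extension property has property (S), with the same constant.*

*(iii) Suppose that $\alpha:X\to Z$ and $\beta:Z\to X$ each take pairs at distance $t$ to pairs at distance at most $a(t+1)$, and that $d_X(\beta\alpha x,x)\le a$ for all $x$. If $Z$ has property (S) with constant $L$, then $X$ has it with a constant $C(a,L)$.*

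*(iv) For each $L$, property (S) with constant $L$ fails for $T(R)$ when its dimension is infinite or sufficiently large.*

*Proof.* (i) The hyperbolic plane is an absolute Lipschitz retract [LPS]. On a measurable fundamental set for $\Gamma$, approximate the finitely many given coefficients uniformly by functions with finitely many values. Extend separately on each set where they are all constant, and then restore the original coefficients at the given points. Since the source is finite, a sufficiently good approximation increases the Lipschitz constant by at most a factor $2$.

(ii) Attach to each $v\in V$ a new point $v'$ by an edge of length $D/2$. The map $v'\mapsto y_v$ is $1$-Lipschitz. Extend it, and let $x_v$ be the value at $v$.

(iii) Apply (S) in $Z$ to the points $\alpha(y_v)$, with $a\,d_V$ and $2aD$ in place of $d_V$ and $D$; here we may assume $a\ge1$. Then map the result back by $\beta$.

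(iv) The cube of Theorem 6.1 satisfies the hypothesis of (S) with $d_V(v,w)=|v-w|$ and $D=\log\log n+C$. Property (S) would give points $x_w$ with
$$\tau(x_w,y_w)\le L(\log\log n+C),$$
and with $\tau(x_v,x_w)\le2L$ for adjacent $v,w$. For large $n$ this contradicts Theorem 6.1(ii). ∎

*Proof of Theorem 7.1.* Theorem 5.1 shows that (1) implies (2). Clearly (2) implies (3), (3) implies (4), and (5) implies (6).

Assume (4). Subdividing geodesics gives $d(\sigma(x),\sigma(x'))\le a(\tau(x,x')+1)$ for some $a$. By Lemma 7.1(i)–(iii), applied to $\sigma$ and $\Phi$, the space $T(R)$ has property (S). By Lemma 7.1(ii) and (iii), the same conclusion follows from (6). In both cases Lemma 7.1(iv) gives (1). These arguments also prove the last assertion of the theorem.

It remains to deduce (5) from (1) and (2). Compose a Lipschitz map with $\sigma$, extend it by Lemma 7.1(i), and project by $\Phi$. This gives the extension property for finite metric spaces, with a fixed constant. Closed balls in $T(R)$ are compact, so Tychonoff's theorem gives it for all metric spaces. ∎

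*Proof of Theorem 7.2.* Suppose that a normed space $X$ is quasi-isometric to $T(R)$. Choose maps $\alpha:X\to T(R)$ and $\beta:T(R)\to X$, and a constant $a\ge1$, so that the hypotheses of Lemma 7.1(iii) hold in both directions. Let $L\ge1$ be the constant of property (S) for $M(R)$. We show that $X$ has property (S).

Let $V$, $D$ and $y_v\in X$ be given, and let $t>0$. By Corollary 4.1, the points $\alpha(ty_v)$ have representatives $\mu_v$ with
$$d(\mu_v,\mu_w)\le2a\big(t\,d_V(v,w)+tD+1\big)+C(|V|).$$
For large $t$, the right side is at most $2at\,d_V(v,w)+3atD$. So there are $\nu_v\in M(R)$ with
$$d(\nu_v,\mu_v)\le3LatD,\qquad d(\nu_v,\nu_w)\le L\big(2at\,d_V(v,w)+1\big).$$
Set $x_v=t^{-1}\beta([\nu_v])$. As $t\to\infty$,
$$\|x_v-y_v\|\le3La^2D+o(1),\qquad\|x_v-x_w\|\le2La^2d_V(v,w)+o(1).$$

Thus $X$ has property (S) with constant $4La^2$, which does not depend on $V$. By Lemma 7.1(iii), $T(R)$ has property (S). By Lemma 7.1(iv), it is finite dimensional. ∎

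**Remark 1.** In the universal Teichmüller space the failure of (4) is almost as strong as possible. For a section $\sigma$, let $\omega(r)$ be the supremum of $d(\sigma(x),\sigma(x'))$ over pairs in the ball of radius $r$ about the base point with $\tau(x,x')\le1$. Choosing extremal coefficients gives $\omega(r)\le2r$. On the other hand, every section satisfies
$$\omega(r)\ge \frac{r}{C\log r}\quad\text{for large }r.$$

To see this, we may assume $\omega(r)\le2r$. By Corollary 3.1, the cube of §6, Step 1, lies in the ball of radius $r/2$ for some $n$ with $\log n\ge r/C$. Then Theorem 6.1(i) gives
$$d(\sigma(y_v),\sigma(y_w))\le|v-w|+C(\omega(r)+1)\log r.$$
Apply property (S) in $M(\Delta)$ and project. Theorem 6.1(ii) forces $C(\omega(r)+1)\log r\ge\frac14\log n$.

**Remark 2.** Property (S) separates the infinite dimensional Teichmüller spaces from the finite dimensional ones and from their models, but not from each other. We do not know whether two of them can be bi-Lipschitz equivalent without being isometric. We also do not know the rate at which the best constant in Theorem 5.1 grows with the dimension.

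## References

[BA] A. Beurling and L. Ahlfors, The boundary correspondence under quasiconformal mappings, *Acta Math.* 96 (1956), 125–142.

[Bo] F. Bonahon, The geometry of Teichmüller space via geodesic currents, *Invent. Math.* 92 (1988), 139–162.

[BS] F. Bonahon and D. Šarić, A Thurston boundary for infinite-dimensional Teichmüller spaces, arXiv:1805.05997.

[Bu] H. Busemann, Problem IV: Desarguesian spaces, *Proc. Sympos. Pure Math.* 28 (1976), 131–141.

[CDV] V. Chepoi, F. Dragan and Y. Vaxès, Core congestion is inherent in hyperbolic networks, *Proc. ACM–SIAM Symposium on Discrete Algorithms*, 2017.

[DE] A. Douady and C. J. Earle, Conformally natural extension of homeomorphisms of the circle, *Acta Math.* 157 (1986), 23–48.

[DM] L. De Rosa and D. Martínez-Granado, Dual spaces of geodesic currents, arXiv:2211.05164.

[Ea] C. J. Earle, On holomorphic cross-sections in Teichmüller spaces, *Duke Math. J.* 36 (1969), 409–415.

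[EE] C. J. Earle and J. Eells, On the differential geometry of Teichmüller spaces, *J. Analyse Math.* 19 (1967), 35–52.

[EL] C. J. Earle and Z. Li, Isometrically embedded polydisks in infinite dimensional Teichmüller spaces, *J. Geom. Anal.* 9 (1999), 51–71.

[EM] D. Epstein and V. Markovic, Extending homeomorphisms of the circle to quasiconformal homeomorphisms of the disk, *Geom. Topol.* 11 (2007), 517–595.

[Fl] A. Fletcher, Local rigidity of infinite-dimensional Teichmüller spaces, *J. London Math. Soc.* 74 (2006), 26–40.

[FM] A. Fletcher and V. Markovic, Infinite dimensional Teichmüller spaces, in *Handbook of Teichmüller Theory, Vol. II*, EMS, 2009.

[GL] F. P. Gardiner and N. Lakic, *Quasiconformal Teichmüller Theory*, AMS, 2000.

[HeS] S. Hensel and J. Sapir, A projection from filling currents to Teichmüller space, *Proc. Amer. Math. Soc.* 151 (2023).

[HHP] T. Haettel, N. Hoda and H. Petyt, Coarse injectivity, hierarchical hyperbolicity, and semihyperbolicity, *Geom. Topol.* 27 (2023), 1587–1633.

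[HS] Y. Hu and Y. Shen, On angles in Teichmüller spaces, *Math. Z.* 277 (2014), 181–193.

[Le] O. Lehto, *Univalent Functions and Teichmüller Spaces*, Springer, 1987.

[LPS] U. Lang, B. Pavlović and V. Schroeder, Extensions of Lipschitz maps into Hadamard spaces, *Geom. Funct. Anal.* 10 (2000), 1527–1553.

[LV] O. Lehto and K. I. Virtanen, *Quasiconformal Mappings in the Plane*, Springer, 1973.

[Ma] V. Markovic, Realization of the mapping class group by homeomorphisms, *Invent. Math.* 168 (2007), 523–566.

[MT] V. Matveev and M. Troyanov, The Binet–Legendre metric in Finsler geometry, *Geom. Topol.* 16 (2012), 2135–2170.

[Pa] S. J. Patterson, The limit set of a Fuchsian group, *Acta Math.* 136 (1976), 241–273.
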